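\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\ddbar}{dd^c}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ph}{\varphi^{\sharp}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[]{Regularization of singular positive metrics\\ on normal K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Demailly proved that a singular positive metric on a compact manifold is a decreasing limit of metrics with analytic singularities, with arbitrarily small loss of positivity and with convergence of Lelong numbers. We prove this on every normal compact K\"ahler space, for arbitrary $(1,1)$-classes. In particular, no new poles are created along the singular locus. We deduce that the non-K\"ahler locus of a big class is analytic, and we obtain an approximate extension theorem which keeps track of singularities.
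\end{abstract}

\section{Introduction}

In what follows, $X$ is a connected normal compact K\"ahler space of dimension $n$, $\omega$ is a K\"ahler form, and $\theta$ is a real $(1,1)$-form with smooth local potentials. A function $\varphi\not\equiv-\infty$ is \emph{$\theta$-psh} if its sum with each local potential of $\theta$ is plurisubharmonic. When $\theta$ represents $c_1(L)$, these functions are the weights of the singular positive metrics on $L$.

Let $d$ be a distance on $X$ which is locally equivalent to the Euclidean distance of local embeddings. The singularities of $\varphi$ are measured by the Lelong numbers
\[
\nu(\varphi,x)=\liminf_{x'\to x}\frac{\varphi(x')}{\log d(x,x')},
\]
and by the generic Lelong numbers $\nu_F(\varphi)$ along prime divisors $F$ on resolutions of $X$. We say that $\varphi$ has \emph{analytic singularities} if locally $\varphi=c\log|f|+O(1)$, where $c\in\mathbb{Q}_{>0}$ and $f=(f_1,\dots,f_N)$ generates a given coherent ideal of $\cO_X$.

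Matsumura \cite{Mat} characterized ample line bundles by the extendability of singular positive metrics from subvarieties. Two theorems lie behind his criterion. The first is the extension theorem of Coman, Guedj and Zeriahi \cite{CGZ}. It allows singular subvarieties, and it was recently carried over to K\"ahler classes in \cite{NPSWZ}. The second is the following.

\begin{theo}[\cite{Dem92}]\label{Dem}
If $X$ is smooth, every $\theta$-psh function is a decreasing limit of $(\theta+\e_m\omega)$-psh functions with analytic singularities, where $\e_m\to0$, and the Lelong numbers converge uniformly.
\end{theo}

Here smoothness has been a real restriction. One can apply Theorem \ref{Dem} on a resolution $Y$, but then the loss of positivity is measured by a K\"ahler form of $Y$. To come back to $X$, one adds poles along the whole singular locus, and all information at the singular points is lost. Regularizing an extension of $\varphi$ to an ambient manifold does not help either (Example \ref{Ex1}). Thus the theory of singular K\"ahler spaces works with weak analytic singularities, defined on a resolution (see \cite{HP}, \cite{Vu}). Our main result removes the restriction.

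\begin{theo}\label{Main}
Let $\varphi$ be a $\theta$-psh function on a connected normal compact K\"ahler space $X$. Then there exist numbers $\e_m\to0$ and $(\theta+\e_m\omega)$-psh functions $\psi_m$ with the following properties.

{\rm(A)} The sequence $\psi_m$ decreases to $\varphi$, and for $x\in X$, $0<r<1$,
\[
\psi_m(x)\le\sup_{d(x,x')<r}\varphi(x')+\e_m|\log r|+C_m .
\]

{\rm(B)} Each $\psi_m$ has analytic singularities and is smooth outside its polar set $Z_m$. There is a normalized blow-up of $X$, isomorphic over $X\setminus Z_m$, on which $\theta+\e_m\omega+\ddbar\psi_m$ is the sum of an effective $\mathbb{Q}$-Cartier divisor and a K\"ahler form.

{\rm(C)} We have $\nu(\varphi,x)-\e_m\le\nu(\psi_m,x)\le\nu(\varphi,x)$ for every $x\in X$, and $\nu_F(\psi_m)\to\nu_F(\varphi)$ for every prime divisor $F$ over $X$.
\end{theo}

In particular, $\psi_m$ is smooth near each point where $\nu(\varphi,x)=0$, however bad the singularity of $X$ may be. The theorem fails for a nodal curve (Example \ref{Ex2}).

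The first consequence is a pointwise positivity criterion. For a class $\alpha$ containing a K\"ahler current, the \emph{non-K\"ahler locus} $E_{nK}(\alpha)$ is the set of points at which all K\"ahler currents in $\alpha$ have positive Lelong number. (All currents are assumed to have local potentials.)

\begin{cor}\label{nK}
The set $E_{nK}(\alpha)$ is analytic. The class $\alpha$ contains a K\"ahler current with analytic singularities which has poles exactly along $E_{nK}(\alpha)$ and is smooth elsewhere.
\end{cor}

The second consequence concerns extension. Compare \cite{CT}, where K\"ahler currents with analytic singularities are extended from submanifolds.

\begin{cor}\label{ext}
Let $V\subset X$ be a connected normal subvariety and $\varphi$ an $\omega|_V$-psh function. Then there are $\omega$-psh functions $\widetilde\psi_m$ on $X$ with analytic singularities such that $\widetilde\psi_m|_V$ decreases to $\varphi$ and $\nu_F(\widetilde\psi_m|_V)\to\nu_F(\varphi)$ for every prime divisor $F$ over $V$.
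\end{cor}

The closest earlier results are of two kinds. First, when $\theta$ is K\"ahler, $\varphi$ is a decreasing limit of smooth $\theta$-psh functions; see \cite{CGZ} for Hodge classes and Cho--Choi \cite{CC} in general. This does not retain the singularities, and no such approximation exists for a class which is not nef. We use \cite{CC} only at the last step, to get pointwise convergence.

Second, on projective varieties the valuative counterpart of our problem is the envelope conjecture of Boucksom and Jonsson \cite{BJ}, which is related to the conjecture of \cite{BBP} on non-nef loci. The envelope conjecture was recently proved by Wu \cite{Wu} and Fang--Han--Xia \cite{FHX}. We do not use these works, and we claim no novelty for purely algebraic consequences of Theorem \ref{Main}. To our knowledge, the theorem for K\"ahler spaces is new.

The proof runs as follows. We add a real variable $\sigma\to-\infty$ and compare functions up to errors $o(|\sigma|)$, as in non-Archimedean pluripotential theory \cite{BJ}. Near a subvariety $S$ we construct two functions. One loses little positivity, but follows $\varphi$ only along $S$. The other detects the singularities of $\varphi$ next to $S$, but loses a fixed amount of positivity. A convex combination, with small weight on the second, improves any approximation which is not yet optimal along $S$.

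The second function is a variant of Skoda's potential \cite{Sko}, and replaces the sum over the sheets of a finite projection, a classical tool on singular spaces (cf.\ \cite{FN}). Gluing near subvarieties follows \cite{DP} and \cite{CT}. The variable $\sigma$ is removed by a Legendre transform, as in \cite{Kis} and \cite{Dem92}.

Section 2 collects standard tools. Section 3 proves Theorem \ref{Main} and its corollaries. Section 4 contains the two examples.

\section{Preliminaries}

We normalize $\ddbar\log|f|=[f=0]$ and assume that $X$ has diameter less than $1$. Continuous functions may take the value $-\infty$ unless they are called finite. A term $O(1)$ is bounded uniformly in the points, the radii and the variable $\sigma$; the bound may depend on all other choices.

On a normal space, a function which is psh off a proper analytic subset and locally bounded above has a unique psh extension \cite{Dem85}. We use Dini's lemma in the following form: on a compact space, if a decreasing family of upper semi-continuous (usc) functions has limit less than a lower semi-continuous (lsc) function $H$, then some member is less than $H$.

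\begin{lemm}\label{glue}
Let $U'_\alpha\Subset U_\alpha$ be finite open coverings of $X$. There is $C>0$ with the following property. Suppose that continuous functions $u_\alpha$ on $U_\alpha$ satisfy $\ddbar u_\alpha\ge\gamma$, and $u_\alpha\le u_\beta+\delta$ on overlaps. Then there is a continuous function $u$ with $\ddbar u\ge\gamma-C\delta\omega$ and $u_\alpha-\delta\le u\le u_\alpha+\delta$.
\end{lemm}

\begin{proof}
Take smooth $0\le\vartheta_\alpha\le1$, equal to $0$ on $U'_\alpha$ and to $1$ near $\partial U_\alpha$. Put $u=\max_\alpha(u_\alpha-2\delta\vartheta_\alpha)$. Near $\partial U_\alpha$ the term with index $\alpha$ can be omitted.
\end{proof}

In particular, each coherent ideal $\fa$ gives a continuous quasi-psh function $\ell_\fa\le0$, locally equal to $\log|f|+O(1)$ for generators $f$. For an analytic set $S$ we write $\ell_S$ for the function of its reduced ideal; thus $\ell_X=-\infty$. By \L ojasiewicz's inequality, $d(x,S)\le Ce^{a\ell_S(x)}$ for some $0<a\le1$. Since holomorphic functions are locally Lipschitz,
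\begin{equation}\label{Lip}
\ell_\fa(x')\le\max\{\ell_\fa(x),\log d(x,x')\}+O(1).
\end{equation}

We need the precise form of Theorem \ref{Dem}. Here $\cI$ denotes the multiplier ideal, and (c) uses the subadditivity theorem \cite{DEL}.

\begin{theo}[{\cite{Dem92}, \cite{Dem15}}]\label{appro}
Let $\varphi$ be $\theta$-psh on a compact K\"ahler manifold $(Y,\omega_Y)$ of dimension $n$. There are functions $\varphi_k\le0$ $(k=1,2,4,\dots)$ and numbers $\delta_k\to0$ such that:

{\rm(a)} $\theta+\delta_k\omega_Y+\ddbar\varphi_k\ge0$;

{\rm(b)} $\varphi_k=k^{-1}\ell_{\cI(k\varphi)}+O(1)$, and on a log resolution $\ddbar\varphi_k$ is the sum of a divisor and a smooth form;

{\rm(c)} $\varphi\le\varphi_k+O(1)$, $\varphi_{2k}\le\varphi_k+O(1)$, and $\nu_F(\varphi_k)\to\nu_F(\varphi)$;

{\rm(d)} $\varphi_k(y)\le\sup_{B(y,r)}\varphi+\frac nk|\log r|+O(1)$.
\end{theo}

We also use the local statement from its proof. Let $u$ be psh on a ball in $\mathbb{C}^N$, and let $(f_j)$ be an orthonormal basis of the holomorphic functions in $L^2(e^{-2ku})$. The \emph{Bergman function} $u_k=\frac1{2k}\log\sum|f_j|^2$ has the singularities of $\cI(ku)^{1/k}$. It satisfies $u\le u_k+O(1)$ and (d), with $N$ in place of $n$, on compact subsets. Replacing the ball by a smaller open set changes $u_k$ by at most $C/k$ on a compact subset of the latter, with $C$ independent of $u$ and $k$.

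\begin{lemm}\label{FS}
Let $S\subset X$ be analytic and let $\mu:S_1\to S$ be a projective modification with $S_1$ normal. Let $\psi$ be a continuous function on $S$ such that $\mu^*(\theta+\ddbar\psi)$ is the sum of an effective $\mathbb{Q}$-Cartier divisor $D$ and a K\"ahler form. Assume that $S$ is normal or that $\psi=-\infty$ on $S_{\rm sing}$. Fix a finite covering of $X$ by small open sets $U_\alpha$.

For each $\delta>0$ there are $m\in\mathbb{N}$, $\delta'>0$, an ideal $\fa\subset\cO_X$, and continuous functions $v_\alpha$ on $U_\alpha$, either $\theta$-psh or $\equiv-\infty$, such that
\begin{align*}
\max\{\psi(x'),t\}-\delta&\le\max\{v_\alpha(x),t\}\le\max\{\psi(x'),t\}+\delta,\\
\max\{v_\alpha(x),t\}&=\max\{m^{-1}\ell_\fa(x),t\}+O(1)
\end{align*}
whenever $x\in U_\alpha$, $x'\in S$ and $t\in[-\infty,\infty)$ satisfy $d(x,x')\le\delta'\min\{1,e^{mt}\}$.
\end{lemm}

\begin{proof}
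Let $\tau_\alpha$ be a potential of $\theta$ on a Stein neighborhood of $\overline U_\alpha$. Then $\tau_\alpha+\psi$ defines a smooth positive metric on $\cO(-D)$ over this neighborhood. On compact sets, such a metric is a uniform limit of metrics $m^{-1}\log|f_\alpha|$, where $f_\alpha$ is a finite family of sections of $\cO(-mD)$ and $m$ is large and divisible. If $S_1$ is smooth, this is the usual peak section argument. In general, embed $S_1$ locally over $S$ in the product of a ball and a projective space, and first extend the metric as in \cite[Section 3]{DP}.

For large $m$ we have $\mu_*\cO(-mD)\subset\cO_S$, because $S$ is normal or the sections vanish to high order along $S_{\rm sing}$. Let $\fa$ be the preimage of this ideal in $\cO_X$. Extend $f_\alpha$ holomorphically near $\overline U_\alpha$ and put $v_\alpha=m^{-1}\log|f_\alpha|-\tau_\alpha$. The estimates hold for $x=x'$. The general case follows from $|f_\alpha(x)-f_\alpha(x')|\le Cd(x,x')$.
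\end{proof}

\begin{theo}[\cite{Ric}, \cite{CC}]\label{smooth}
{\rm(1)} A class on $X$ which contains a K\"ahler current with finite continuous potentials is a K\"ahler class.

{\rm(2)} Every $\omega$-psh function on $X$ is a decreasing limit of smooth strictly $\omega$-psh functions.
\end{theo}

Part (1) is Richberg's theorem. Part (2) is the approximation by continuous $\omega$-psh functions of \cite{CC}, followed by Richberg's theorem.

\section{Proof of Theorem \ref{Main}}

We assume $\varphi\le0$ and fix an integer $A\ge3$ with $\theta+A\omega\ge0$. Fix a projective resolution $\pi:Y\to X$ and a K\"ahler form $\omega_Y$. We often omit $\pi^*$. Let $\varphi_k$ be the functions on $Y$ given by Theorem \ref{appro}, and put
\[
\varphi_k^+(x)=\max_{\pi^{-1}(x)}\varphi_k,\qquad \varphi_k^-(x)=\min_{\pi^{-1}(x)}\varphi_k .
\]
These are usc and lsc respectively. Since $X$ is normal, the fibers of $\pi$ are connected. This makes $\varphi_k$ asymptotically constant on them.

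\begin{lemm}\label{fiber}
For every $k$ and $0<\eta<1$ there are $k'$ and $a>0$ such that
\[
\varphi_{k'}^+(x')\le(1-\eta)\max\{\varphi_k^-(x),\,a\log d(x,x')\}+O(1).
\]
\end{lemm}

\begin{proof}
For an arc $\gamma:(\mathbb{C},0)\to Y$, possibly constant, put $\nu_k(\gamma)=k^{-1}\operatorname{ord}_0\gamma^*\cI(k\varphi)\in[0,\infty]$. These numbers increase with $k$ to a limit $\nu(\gamma)$. We first show that $\nu(\gamma)=\nu(\gamma')$ when $\pi\gamma=\pi\gamma'$.

The pull-back of $\pi$ by $\pi\gamma$ is a projective family over a disc with connected fibers. So $\gamma$ and $\gamma'$ are joined by a chain of irreducible curves in its geometric generic fiber. After a ramified base change, we may therefore assume that they lift to sections of a smooth surface $\Sigma$, projective with connected fibers over a disc $\Delta$, where $\Sigma\to Y\to X$ factors through $\Delta$. It suffices to show $\nu(\gamma')\ge\nu(\gamma)$. We may assume that no $\varphi_k$ is identically $-\infty$ on $\Sigma$, since otherwise $\nu(\gamma')=\infty$.

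Blow up the center of $\gamma$ successively $R$ times, and let $\sum m_iE_i$ be the central fiber. Let $E_0$ and $E_1$ be the components which meet $\gamma$ and $\gamma'$; then $m_0=m_1=1$. Let $a_i(k)$ be the generic Lelong number of $\varphi_k$ along $E_i$. The current
\[
\theta+\delta_k\omega_Y+\ddbar\varphi_k-\sum a_i(k)[E_i]
\]
restricts to a positive current on each $E_j$, and $\theta\cdot E_j=0$. Hence $(\sum a_i(k)E_i)\cdot E_j\le C\delta_k$. The sum of these intersection numbers with weights $m_j$ is zero, so all of them tend to $0$. By Zariski's lemma, $a_0(k)-a_1(k)\to0$. On the other hand, for $l\le k$,
\[
\nu_k(\gamma')\ge a_1(k),\qquad a_0(k)\ge a_0(l)\ge\min\{\nu_l(\gamma),R/l\}.
\]
Letting $k$, then $R$, then $l$ tend to infinity gives the claim.

Next we show that, for large $k'$,
\begin{equation}\label{exact}
\varphi_{k'}(y')\le(1-\eta)\varphi_k(y)+O(1)\quad\text{on }Y\times_XY.
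\end{equation}
We work on a resolution of each irreducible component. If $\varphi_k(y)\equiv-\infty$ there, the claim for constant arcs and Baire's theorem give $\varphi_{k'}(y')\equiv-\infty$ for some $k'$. Otherwise we may assume that $\varphi_k(y)$ has divisorial singularities. Apply the claim to an arc transverse to each of these finitely many divisors at a very general point. For large $k'$, the order of $\varphi_{k'}(y')$ along each of them is then at least $1-\eta$ times that of $\varphi_k(y)$. This proves \eqref{exact}.

Finally, by \L ojasiewicz's inequality, any $(y,y')$ lies within distance $Cd(\pi y,\pi y')^{a'}$ of $Y\times_XY$, for some $a'>0$. The lemma follows from \eqref{exact} and \eqref{Lip}, with $a=a'/k'$.
\end{proof}

We now introduce the variable $\sigma\le-1$. If $\rho$ is a local potential of $\omega$, a function $u(x,\sigma)$ gives the function $u(x,\operatorname{Re}w+\rho(x))$ of $x$ and a complex variable $w$. We define $\ddbar u$ through this function; positivity does not depend on the choice of $\rho$. Thus
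\[
\ddbar\sigma=\omega ,
\]
and $A\sigma$ is $\theta$-psh. Lemma \ref{glue} applies without change to functions of $(x,\sigma)$.

We call a function of $(x,\sigma)$ \emph{piecewise logarithmic} (PL) if it differs by $O(1)$ from an expression formed from $\sigma$ and finitely many functions $\max\{\ell_\fa,a\sigma\}$, $a\in\mathbb{Q}_{>0}$, by maxima, minima and rational linear combinations.

Let $\fX$ be the compact Hausdorff space of ultrafilters on the set $X\times(-\infty,-1]$ along which $\sigma\to-\infty$. Every function $u(x,\sigma)$ defines a continuous function
\[
\hat u:\fX\to[-\infty,\infty],\qquad \hat u(p)=\lim_p u/|\sigma| .
\]
This applies in particular to functions of $x$ alone. If $\hat u<\hat v$ at every $p$ which contains a set $T$, then $u<v$ on $T$ for $\sigma\ll0$. For an analytic set $S$, put $S^\sharp=\{\hat\ell_S=-\infty\}$. This set is closed, and $(S_1\cup S_2)^\sharp=S_1^\sharp\cup S_2^\sharp$.

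By Lemma \ref{fiber}, for every $k$ and $\eta>0$ there are $k'$ and $R$ with
\begin{equation}\label{near}
\varphi^+_{k'}(x')\le\max\{\varphi_k^-(x),A\sigma\}+\eta|\sigma|+O(1)\quad\text{if }d(x,x')\le e^{R\sigma}.
\end{equation}
Therefore the two decreasing limits
\[
\ph:=\lim_k\max\{\hat\varphi_k^+,-A\}=\lim_k\max\{\hat\varphi_k^-,-A\}
\]
agree. They define a usc function $\ph:\fX\to[-A,0]$, which we shall approximate. The first construction does this up to a usc error, with a fixed loss of positivity.

\begin{prop}\label{Key}
There exist a bounded usc function $\chi$ on $\fX$ and a constant $C_0$ with the following property. For every $\eta>0$ and every lsc function $H>\ph+\chi$, there is a finite continuous PL function $P$ such that
\[
\ddbar P\ge-C_0\omega,\qquad \ph+\chi-\eta\le\hat P<H .
\]
\end{prop}

\begin{proof}
\emph{Step 1: potentials on ambient balls.}
Embed finitely many open sets $U_\alpha\subset X$ as closed analytic subsets of the ball $B_4\subset\mathbb{C}^N$, inside the hyperplane $z_N=0$. We use the same $N$ for all $\alpha$, and arrange that the sets $U_\alpha\cap B_1$ cover $X$.

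Fix $\alpha$, and put $Y'=\pi^{-1}(U_\alpha\cap B_3)$. Choose a cut-off function $\vartheta$ supported in $U_\alpha$ and equal to $1$ on $U_\alpha\cap B_3$. Choose a smooth function $\lambda$ on $X$ such that $\lambda$ and $\varphi+\lambda$ are psh on $U_\alpha\cap B_3$. For $y\in Y$ and $z\in B_2$ put
\[
G_z(y)=\vartheta(\pi y)\log|\pi(y)-z|,\qquad u_\sigma=\max\{\varphi,A\sigma\}+\lambda .
\]
After replacing $\omega_Y$ by a large multiple, the closed current
\[
\Omega=\omega_Y+C\ddbar|z|^2+\ddbar G
\]
is positive on $Y\times B_2$.

For a bounded $\omega_Y$-psh function $g$, write $\omega_g=\omega_Y+\ddbar g$ and $I(g)=\int_Yu_\sigma\,\omega_g^n$. Integration by parts gives
\begin{equation}\label{Stokes}
I(g)-I(g')=\sum_{j=0}^{n-1}\int_Y(g-g')\,\ddbar u_\sigma\wedge\omega_g^j\wedge\omega_{g'}^{n-1-j}.
\end{equation}
Since $\ddbar u_\sigma\ge-C\omega_Y$, the measures here have total variation bounded by a cohomological constant. They are positive on $Y'$. Hence
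\begin{equation}\label{mono}
I(g')\le I(g)+O(1)
\end{equation}
whenever $g'\le g+O(1)$ on $Y$ and $g'=g+O(1)$ outside $Y'$.

For $z\in B_2\setminus U_\alpha$ put $\Psi_\alpha(z,\sigma)=I(G_z)+C'|z|^2$. If $C'$ is large, then $\Psi_\alpha(z,\operatorname{Re}w)$ is psh in $(z,w)$ for $\operatorname{Re}w<0$. Indeed, the Levi form of $I(G_z)$ is the fiber integral of $\ddbar u_{\operatorname{Re}w}\wedge\Omega^n$. This current is positive over $Y'$. Outside $Y'$ the form $\Omega$ is bounded and $\ddbar u_{\operatorname{Re}w}\ge-C\omega_Y$.

Being bounded above, $\Psi_\alpha$ extends to a psh function across $U_\alpha$. It is convex in $\sigma$, with slopes in $[0,B]$ for a fixed integer $B\ge A\int\omega_Y^n$, and $\Psi_\alpha\ge B\sigma-O(1)$.

Two embeddings of a germ into $\mathbb{C}^N$ differ by a local biholomorphism of $\mathbb{C}^N$. Under it, the kernels $G_z$ change by bounded functions. So \eqref{Stokes} shows that $\Psi_\alpha$ and $\Psi_\beta$ differ by $O(1)$ under these identifications.

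For each $x\in X$ choose $\alpha$ with $x\in U_\alpha\cap B_1$, and put
\[
\Psi(x,r,\sigma)=\Psi_\alpha(x+re_N,\sigma),\qquad g_{x,r}=G_{x+re_N}.
\]
On $Y'$ we have $g_{x,r}=\frac12\log(|\pi(y)-x|^2+r^2)$. By \eqref{mono},
\begin{equation}\label{supball}
\sup_{|z-x|\le r}\Psi_\alpha(z,\sigma)=\Psi(x,r,\sigma)+O(1).
\end{equation}
Let $\Psi_R$ be the continuous function on $\fX$ defined by $\Psi(x,e^{R\sigma},\sigma)$. As $R\to\infty$, it decreases to a function $\Psi^\sharp$ with values in $[-B,0]$.

\emph{Step 2: semi-continuity.}
For each $x$ choose $y\in\pi^{-1}(x)$, and coordinates $\zeta$ centered at $y$, obtained by translation from a fixed finite atlas. Let $\bar u(s)$ be the mean of $u_\sigma$ on the sphere $|\zeta|=s$. By Harnack's inequality and convexity of the supremum in $\log s$, we have $\bar u(s)=\sup_{|\zeta|\le s}u_\sigma+O(1)$. Thus Theorem \ref{appro} and \eqref{Lip} give
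\[
\max\{\varphi_k(y)+\tfrac nk\log s,A\sigma\}-O(1)\le\bar u(s)\le\max\{\varphi_k(y),\tfrac1k\log s,A\sigma\}+O(1).
\]
Let $\bar u_R$ be the continuous function on $\fX$ defined by $\bar u(e^{R\sigma})$. These inequalities show that $\bar u_R\to\ph$ pointwise as $R\to\infty$.

Let $\gamma_s\le0$ be $\log\max\{|\zeta|,s\}$ multiplied by a fixed cut-off function. Choose a rational $0<\kappa<1/2$ such that $\kappa\gamma_s$ is $\omega_Y$-psh for all small $s$. For small $r$ and $r'\le s\le r^2$, put
\[
g_s=\max\{g_{x,r'},\ (1-\kappa)\log r+\kappa\gamma_s\}.
\]
Then $g_{x,r'}\le g_{r'}\le g_{r^2}\le g_{x,\sqrt r}+O(1)$, and all these functions are uniformly bounded outside $Y'$.

Since $\pi$ is Lipschitz, $g_{x,r'}\le\gamma_{r'}+O(1)$ on the ball $|\zeta|\le2r^2$. So on this ball the second entry of the maximum dominates. Outside $|\zeta|\le r^2$ we have $g_{r'}=g_{r^2}$. We apply \eqref{Stokes} to these two functions and discard the terms containing $\omega_Y$, which are non-negative. This gives
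\[
I(g_{r^2})-I(g_{r'})\ge\kappa^n\int_{|\zeta|<2r^2}u_\sigma\big((\ddbar\gamma_{r^2})^n-(\ddbar\gamma_{r'})^n\big)=\kappa^n\big(\bar u(r^2)-\bar u(r')\big).
\]
Together with \eqref{mono}, we obtain
\[
\Psi(x,\sqrt r,\sigma)-\Psi(x,r',\sigma)\ge\kappa^n\big(\bar u(r^2)-\bar u(r')\big)-O(1).
\]
Take $r=e^{2R\sigma}$ and $r'=e^{R'\sigma}$, pass to $\fX$, and let $R'\to\infty$. We get
\[
\chi:=\kappa^{-n}\Psi^\sharp-\ph\le\kappa^{-n}\Psi_R-\bar u_{4R}.
\]
The right side is continuous and tends pointwise to $\chi$ as $R\to\infty$. Hence $\chi$ is an infimum of continuous functions, and is usc.

\emph{Step 3: approximation.}
Fix an integer $l$. For $b\in l^{-1}\mathbb{Z}\cap[0,B]$, put
\[
\Psi_{\alpha,b}(z)=\inf_{\sigma<0}\big(\Psi_\alpha(z,\sigma)-b\sigma\big).
\]
These functions are psh by Kiselman's minimum principle \cite{Kis}, and $\Psi_{\alpha,B}$ is bounded. By convexity in $\sigma$,
\begin{equation}\label{Leg}
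\Psi_\alpha+\sigma/l\le\max_b(\Psi_{\alpha,b}+b\sigma)\le\Psi_\alpha .
\end{equation}
Let $\Psi_{\alpha,b,k}$ be the Bergman functions of $\Psi_{\alpha,b}$. By Step 1 and the localization of Bergman functions, their restrictions to $X$ differ on overlaps of the sets $U_\alpha\cap B_{3/2}$ by a constant \emph{independent of $b$ and $k$}. Their ideals glue to a coherent ideal on $X$. Discard those $b$ for which this ideal is zero.

Lemma \ref{glue} gives functions $P_{b,k}$ on $X$ with analytic singularities and $\ddbar P_{b,k}\ge-C\omega$, where $C$ is independent of $b$ and $k$. Put
\[
P=\kappa^{-n}\max_b(P_{b,k}+b\sigma).
\]
Since $P_{B,k}$ is bounded, $P$ is finite, continuous and PL. Since $b\ge0$, we have $\ddbar P\ge-\kappa^{-n}C\omega$.

By \eqref{supball}, \eqref{Leg} and the upper bound for Bergman functions, we have $\kappa^n\hat P\le\Psi_R+NR/k$ for all $R$. For the lower bound, apply \eqref{Leg} at $z=x+e^{R'\sigma}e_N$ with $R'\ge kB$. By \eqref{Lip},
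\[
\Psi_{\alpha,b}(z)\le\Psi_{\alpha,b,k}(z)+O(1)\le\max\{\Psi_{\alpha,b,k}(x),B\sigma\}+O(1).
\]
Hence $\kappa^n\hat P\ge\Psi^\sharp-1/l$. Choose $R$ by Dini's lemma so that $\kappa^{-n}\Psi_R<H$, and then take $k$ and $l$ large.
\end{proof}

The second construction loses little positivity, but is accurate only along a given subvariety.

\begin{prop}\label{Key2}
Let $S\subseteq X$ be irreducible and analytic. There is an analytic set $S'\subsetneq S$ with the following property. Let $p\in S^\sharp\setminus S'^\sharp$ satisfy $\ph(p)>-A$, let $\eta>0$, and let $H>\ph$ be lsc. Then there is a finite continuous PL function $v$ on a tube $\{\ell_S<R\sigma,\ \sigma\ll0\}$ such that
\[
\theta+\eta\omega+\ddbar v\ge0,\qquad \hat v<H\ \text{on }S^\sharp,\qquad \hat v(p)>\ph(p)-\eta .
\]
\end{prop}

\begin{proof}
Let $\mu:\widetilde S\to S$ be a projective resolution, isomorphic over $S_{\rm reg}$. There are an effective $\mathbb{Q}$-divisor $E$ with support $\mu^{-1}(S_{\rm sing})$ and a metric on it such that $\widetilde\omega=\mu^*\omega+\ddbar\log|s_E|-[E]$ is K\"ahler. Let $W$ be a K\"ahler resolution of a component of $Y\times_X\widetilde S$ dominating $\widetilde S$. Let $q:W\to\widetilde S$ be the projection and $e$ its relative dimension. Fix a K\"ahler form $\omega_W\ge\omega_Y$. Choose $S'\supset S_{\rm sing}$ so that $q$ is a submersion over $S\setminus S'$.

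The fiber volume $c=q_*(\omega_W^e)$ is constant. Write
\[
c^{-1}q_*(\omega_W^{e+1})=\beta+\ddbar g,
\]
with $\beta$ smooth and $g\le0$ quasi-psh on $\widetilde S$. We claim that $g\ge C\ell_{S'}-O(1)$. By \L ojasiewicz's inequality, the left side is a smooth form of size at most $Ce^{-C\ell_{S'}}$ over $S\setminus S'$. So on a ball of radius $r=c'e^{C'\ell_{S'}}$ around a given point, the Laplacian of $g$ is at most $r^{-2}$. The value at the center is then at least the mean minus $O(1)$. That mean is at least $C\log r-O(1)$, which proves the claim.

For each $x$ choose a nearest point $x'\in S$. Along every ultrafilter in $S^\sharp$ we have $d(x,x')\le e^{R\sigma}$ for all $R$. Let $p'$ be the image of $p$ under $(x,\sigma)\mapsto(x',\sigma)$. By \eqref{Lip} and \eqref{near},
\begin{equation}\label{pp}
\hat\ell_{S'}(p')>-\infty,\qquad \hat\varphi_k^-(p')\ge\ph(p)\quad\text{for all }k.
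\end{equation}
In particular, $\varphi_k$ is not identically $-\infty$ on $W$. So
\[
u_k=c^{-1}q_*(\varphi_k\,\omega_W^e)+\delta_kg
\]
defines a $(\theta+\delta_k\beta)$-psh function on $\widetilde S$. It satisfies
\[
\varphi_k^-+C\delta_k\ell_{S'}-O(1)\le u_k\le\varphi_k^+ .
\]

Apply Theorem \ref{appro} to $u_k$, with index $l$. We obtain a function $v_1$ with $\theta+\delta\widetilde\omega+\ddbar v_1\ge0$, where the rational number $\delta$ is as small as we like if $k$, and then $l$, are large. Add $2\delta\log|s_E|$ to $v_1$. Then pass to a log resolution of $v_1$, and add $\delta''\log|s_{E_1}|$. Here $E_1$ is an effective exceptional divisor with $-E_1$ relatively ample, supported in the polar set of $v_1$, and $\delta''$ is very small. The resulting function $\psi\le v_1+O(1)$ on $S$ satisfies the hypotheses of Lemma \ref{FS} for the form $\theta+\frac\eta2\omega$.

By \eqref{pp} we have $\hat\psi(p')>\ph(p)-\eta$, if $k$ and $l$ are large and then $\delta''$ is small. For an upper bound, choose $k_1$ and $\eta_1>0$ by Dini's lemma so that
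\[
\max\{\hat\varphi_{k_1}^-,-A\}+2\eta_1<H .
\]
Theorem \ref{appro}(d) gives
\[
\psi(x')\le\sup_{d(x',x'')\le Ce^{R_1\sigma}}\varphi_k^+(x'')+\frac{nR_1}{l}|\sigma|+O(1).
\]
Take $R_1$ and $k$ large according to \eqref{near}, and then take $l$ large. We obtain
\[
\psi(x')\le\max\{\varphi^-_{k_1}(x),A\sigma\}+2\eta_1|\sigma|+O(1)
\]
along every ultrafilter in $S^\sharp$.

Finally, apply Lemma \ref{FS} with $t=A\sigma$. On a tube with $R$ large, the functions $\max\{v_\alpha,A\sigma\}$ are $(\theta+\frac\eta2\omega)$-psh, and they differ by an arbitrarily small constant on overlaps. Lemma \ref{glue} glues them to a PL function $v=\max\{\psi(x'),A\sigma\}+O(1)$ with the required properties.
\end{proof}

We now combine the two constructions.

\begin{prop}\label{Key3}
Let $\e>0$, and let $\Phi>\ph$ be a finite continuous function on $\fX$. Then there is a finite continuous PL function $Q$ on some $X\times(-\infty,\sigma_0]$ such that
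\[
\theta+\e\omega+\ddbar Q\ge0,\qquad \ph-\e<\hat Q<\Phi .
\]
\end{prop}

\begin{proof}
Let $\mathcal{A}$ be the set of functions with all the stated properties except the lower bound. It contains $A\sigma$ and is stable under maxima. The function $\Lambda=\sup_{Q\in\mathcal A}\hat Q$ is lsc, and $-A\le\Lambda\le\Phi$. By Dini's lemma, it suffices to show $\Lambda\ge\ph$. Assume the contrary.

\emph{Step 1: choice of a point.}
Let $S_0$ be a minimal analytic set with $\{\ph>\Lambda\}\subset S_0^\sharp$, and let $S$ be one of its irreducible components. Let $S''$ be the union of the other components and the set $S'$ of Proposition \ref{Key2}. Put $h=\ell_{S''}$. By minimality, $\hat h$ is finite at some point where $\ph>\Lambda$. So for small rational $\delta>0$ we have $\delta\ddbar h\ge-\frac\e4\omega$, and the usc function
\[
\mathcal D=\ph+\delta\hat h-\Lambda
\]
has a positive maximum $M$. Note that $\mathcal D\le0$ outside $S^\sharp$.

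Choose a point $p$ of the compact set $\{\mathcal D=M\}$ at which $\chi$ is \emph{largest}. Then $p\in S^\sharp\setminus S'^\sharp$ and $\ph(p)>-A$. Put $\chi_0=\chi-\chi(p)$, and fix $C_1\ge|\chi|+|\chi_0|$. The set $N=\{\chi_0<M/4\}$ is open and contains $\{\mathcal D=M\}$. Hence $\mathcal D\le M-\gamma$ outside $N$, for some $0<\gamma<M$. Let $\Gamma$ be the lsc function equal to $M$ on $N$ and to $M-\gamma$ elsewhere. Fix a rational $\eta>0$, small compared with $\e$, $\gamma$, $M$ and the reciprocals of $M$, $A$, $C_0$, $C_1$.

\emph{Step 2: a competitor on a tube.}
Since $\mathcal D\le\Gamma$, Proposition \ref{Key2} gives a function $v$ with $\theta+\frac\e4\omega+\ddbar v\ge0$, with $\hat v(p)>\ph(p)-\eta M/8$, and with
\begin{equation}\label{vup}
\hat v<\min\{\Phi,\ \Lambda-\delta\hat h+\Gamma+\eta M/8\}
\end{equation}
on $S^\sharp$. This condition is open. So it holds on the compact set $T=\{\hat\ell_S\le-R\}$ for a large integer $R$. We take $R$ so large that $v$ is defined on a strictly wider tube. Put $T_0=\{\hat\ell_S=-R\}$, which is empty if $S=X$.

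Consider the usc function on $T$
\[
\mathcal W=(1-\eta)\hat v+\eta(\ph+\chi)+\delta\hat h-a,\qquad a=M+\eta\chi(p)-\eta M/2 .
\]
Equivalently, $\mathcal W=(1-\eta)\hat v+\eta(\ph+\chi_0)+\delta\hat h-M+\eta M/2$. We claim that
\begin{equation}\label{three}
\mathcal W(p)>\Lambda(p)+3\eta M/8,\qquad \mathcal W<\Phi\ \text{on }T,\qquad \mathcal W<\Lambda\ \text{on }T_0 .
\end{equation}
The first inequality follows from $\mathcal D(p)=M$ and $\chi_0(p)=0$. The second follows from $\mathcal W<\Phi+\eta C_1-M+\eta M/2$.

For the third, $T_0$ does not meet $S^\sharp$, so $\ph+\delta\hat h\le\Lambda$ on $T_0$. With \eqref{vup}, this gives
\[
\mathcal W-\Lambda\le(1-\eta)\Gamma+\eta M/8+\eta\chi_0-M+\eta M/2\quad\text{on }T_0.
\]
On $N$ the right side is at most $-\eta M/8$. Outside $N$ it is at most $-\gamma+\eta(C_1+M)<0$. This proves \eqref{three}.

Increase $a$ by less than $\eta M/8$ to make it rational; it is positive. For $P$ as in Proposition \ref{Key}, put
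\[
w=(1-\eta)v+\eta P+\delta h+a\sigma .
\]
The last two inequalities in \eqref{three} are strict upper bounds for $\ph+\chi$ by lsc functions on closed sets. So we can choose $P$ with $\hat P\ge\ph+\chi-M/8$ and
\[
\hat w(p)>\Lambda(p),\qquad \hat w<\Phi\ \text{on }T,\qquad \hat w<\Lambda\ \text{on }T_0 .
\]
The constant $C_0$ does not depend on this choice. Hence
\[
\theta+\e\omega+\ddbar w\ge\big(\e/2-\eta(A+C_0)+a\big)\omega\ge0 .
\]

\emph{Step 3: gluing.}
By compactness, some $Q\in\mathcal A$ satisfies $\hat w<\hat Q$ on $T_0$. Then $w<Q$ on a collar $\{|\ell_S-R\sigma|\le c|\sigma|\}$, for small $c>0$ and $\sigma\ll0$. Define
\[
Q'=\begin{cases}\max\{Q,w\}&\text{where }\ell_S<R\sigma,\\ Q&\text{elsewhere.}\end{cases}
\]
This function is finite, continuous and $(\theta+\e\omega)$-psh, and $\hat Q'<\Phi$.

It is also PL. Indeed, replacing $h$ by $\max\{h,a'\sigma\}$ with $a'$ large does not change $Q'$, so we may assume that $w$ is PL. Let $w_0$ and $Q_0$ be expressions as in the definition of PL functions, for $w$ and $Q$. For large $K$, up to $O(1)$, the function $Q'$ equals
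\[
\max\Big\{Q_0,\ \min\big\{w_0,\ Q_0+K\big(R\sigma-\max\{\ell_S,(R+1)\sigma\}\big)\big\}\Big\}.
\]
Thus $Q'\in\mathcal A$. But $\hat Q'(p)\ge\hat w(p)>\Lambda(p)$, a contradiction.
\end{proof}

Next we remove the variable $\sigma$.

\begin{prop}\label{Key4}
For every $k$ and $0<\e<1/2$ there is a continuous $(\theta+3\e\omega)$-psh function $\psi$ on $X$ with the following properties.

{\rm(1)} $\varphi_{k'}^+-O(1)\le\psi\le(1-\e)\varphi_k^++O(1)$ for some $k'$.

{\rm(2)} The polar set $Z$ of $\psi$ is analytic. Outside $Z$ we have $\psi=c(\ell_{\mathfrak c}-\ell_{\mathfrak d})+O(1)$, where $c\in\mathbb{Q}_{>0}$ and the ideals $\mathfrak c$, $\mathfrak d$ have no zeros outside $Z$.
\end{prop}

\begin{proof}
Apply Proposition \ref{Key3} with $\Phi=\max\{\hat\varphi_k^+,-A\}+\e$. By Dini's lemma, after decreasing $\sigma_0$, we have for some $k'$
\begin{equation}\label{sand}
\varphi_{k'}^++\e\sigma\le Q\le\max\{\varphi_k^+,A\sigma\}-\e\sigma .
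\end{equation}
Write $Q=Q_0+O(1)$, where $Q_0$ is formed from $\sigma$ and the functions $\max\{\ell_{\fa_i},a_i\sigma\}$. For fixed $x$, the function $Q_0$ is piecewise affine in $\sigma$, and its slopes lie in a fixed finite set. Its slope $s(x)$ near $-\infty$ depends only on which $\fa_i$ vanish at $x$. Choose rational numbers $\e<b'<b<2\e$ such that no slope lies in $[b',b]$. Put
\[
\psi(x)=\inf_{\sigma\le\sigma_0}\big(Q(x,\sigma)-b\sigma\big),
\]
and define $\psi'$ in the same way with $b'$. Property (1) follows from \eqref{sand}. For the upper bound, take $\sigma=\min\{\sigma_0,\varphi_k^+/A\}$, or let $\sigma\to-\infty$ if $\varphi_k^+=-\infty$.

If $s(x)>b$, then $\psi(x)=-\infty$. If $s(x)<b$, then $Q(x,\sigma)-b\sigma\to+\infty$ as $\sigma\to-\infty$. By convexity in $\sigma$, the infimum at all nearby points is then attained in a fixed compact interval. So $\psi$ is finite and continuous near $x$. Since $\psi$ is usc, it is continuous everywhere. The set $Z=\{s>b\}$ is closed and constructible, hence analytic. The same holds for $\psi'$, with the same $Z$.

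If $\tau$ and $\rho$ are local potentials of $\theta+\e\omega$ and $\omega$, then
\[
\tau+b\rho+\psi=\inf_w\big(\tau+Q(\,\cdot\,,\operatorname{Re}w+\rho)-b\operatorname{Re}w\big).
\]
This is psh on $X_{\rm reg}$ by Kiselman's principle, and hence on $X$. So $\psi$ is $(\theta+3\e\omega)$-psh.

It remains to prove (2). We use two elementary facts about continuous, homogeneous, piecewise linear functions with rational coefficients on a cone. Minimizing over one variable preserves this class, when the result is finite. Also, each such function is a difference of two maxima of linear forms with non-negative rational coefficients. Since sums and products of ideals correspond to maxima and sums of the functions $\ell$, we get $\psi'=c'(\ell_{\mathfrak c'}-\ell_{\mathfrak d'})+O(1)$ generically, for some ideals. On a modification, $\psi'$ therefore has divisorial singularities. They lie over $Z$, and so $\psi'\ge C\ell_Z-O(1)$.

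Now $Q-b\sigma\ge\psi'+(b-b')|\sigma|$. Hence, for some integer $C_2$,
\[
\psi=\inf_{C_2\ell_Z\le\sigma\le0}(Q_0-b\sigma)+O(1)\quad\text{outside }Z.
\]
In this range of $\sigma$, replacing $\fa_i$ by $\fa_i+\cI_Z^{j}$ with $j\ge a_iC_2$ changes $Q_0$ only by $O(1)$. These new ideals have no zeros outside $Z$. The same two facts now give (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $\psi$ as in Proposition \ref{Key4}, with $\e$ rational. Let $\mu:X'\to X$ be the normalized blow-up of $\mathfrak c\mathfrak d\,\cI_Z$, and let $E$ be the corresponding divisor. Then $X'$ is a normal compact K\"ahler space, $\mu$ is an isomorphism outside $Z$, and $\mu^*\omega-\delta c_1(E)$ is a K\"ahler class for small $\delta>0$. Moreover, $\psi\circ\mu=\log|s_D|+O(1)$ for an effective $\mathbb{Q}$-Cartier divisor $D$ with the same support $\mu^{-1}(Z)$ as $E$.

Choose a small rational $\delta>0$ with $\delta E\le\e D$, and put $D_1=(1-\e)(D+\delta E)$. Then
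\begin{equation}\label{type}
(1-\e)D\le D_1\le(1-\e^2)D .
\end{equation}
The function $(1-\e)(\psi+\delta\log|s_E|)$ shows that the class
\[
\alpha'=\mu^*\big(\theta+(A+4)\e\omega\big)-c_1(D_1)
\]
contains a K\"ahler current with bounded potentials. Apply Proposition \ref{Key4} on $X'$ to such a potential. By (1), it gives a K\"ahler current in $\alpha'$ with finite continuous potentials. So $\alpha'$ is a K\"ahler class by Theorem \ref{smooth}(1).

In particular, $-D_1$ is $\mu$-ample. For large and divisible $j$, the ideal $\mu_*\cO(-jD_1)\subset\cO_X$ therefore generates $\cO(-jD_1)$. Hence any function of the form $\log|s_{D_1}|+(\text{smooth})$ on $X'$ has analytic singularities as a function on $X$.

Choose the metric on $D_1$ so that the corresponding representative $\omega'$ of $\alpha'$ is K\"ahler. Since $\varphi\le\psi+O(1)$ and $D_1\le D$, the function $\varphi\circ\mu-\log|s_{D_1}|$ extends to an $\omega'$-psh function on $X'$. Apply Theorem \ref{smooth}(2) to it and add back $\log|s_{D_1}|$. We obtain functions $\psi^{(j)}$ on $X$ which decrease to $\varphi$ and satisfy (B), with loss $(A+4)\e$. By \eqref{type},
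\begin{equation}\label{final}
(1-\e^2)\varphi_{k'}^+-O(1)\le\psi^{(j)}\le(1-\e)^2\varphi_k^++O(1).
\end{equation}

We now carry out this construction for a sequence of pairs $(k,\e)$ with $k\to\infty$ and $\e\to0$. By \eqref{final}, we can choose each pair so that its functions are at least as singular as those of the preceding pair.

Suppose that $\psi_m\ge\varphi+2^{-m}$ has been chosen, and let $\psi^{(j)}$ belong to the next pair. On a common resolution, the differences $\psi^{(j)}-\psi_m$ extend to usc functions which are uniformly quasi-psh. They decrease to a function which is at most $-2^{-m}$. By Dini's lemma, $\psi_{m+1}:=\psi^{(j)}+2^{-m-1}\le\psi_m$ for large $j$. We also take $\psi_{m+1}$ within $C2^{-m}$ of $\varphi$ in $L^1$. Then $\psi_m$ decreases to $\varphi$ almost everywhere, and hence everywhere.

By \eqref{final} and Lemma \ref{fiber}, for any fixed $k$ and $\eta>0$ we have
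\[
\psi_m\circ\pi\le(1-\eta)\varphi_k+O(1)\quad\text{for all large }m.
\]
With Theorem \ref{appro}(c), this gives $\nu_F(\psi_m)\to\nu_F(\varphi)$. We also have $\sup_{B(y,r)}\varphi\ge-C|\log r|-O(1)$ uniformly on $Y$, and $\pi$ is Lipschitz. So Theorem \ref{appro}(d) gives the inequality in (A) with coefficient $C\eta+n/k$. Thus (A) holds after enlarging the sequence $\e_m\to0$. The remaining part of (C) follows from (A).
\end{proof}

\begin{proof}[Proof of Corollary \ref{nK}]
By Theorem \ref{Main}, the class $\alpha$ contains K\"ahler currents with analytic singularities which are smooth off their polar sets. Choose one whose polar set $Z$ is minimal. Clearly $E_{nK}(\alpha)\subset Z$.

If $x\in Z\setminus E_{nK}(\alpha)$, take a K\"ahler current in $\alpha$ with zero Lelong number at $x$. The maximum of the two potentials has zero Lelong numbers at $x$ and outside $Z$. Applying Theorem \ref{Main} to it produces a strictly smaller polar set, a contradiction.
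\end{proof}

\begin{proof}[Proof of Corollary \ref{ext}]
Apply Theorem \ref{Main} on $V$ with $\theta=\omega$. We may assume that $\psi_1\le0$ and that $\e_m$ is rational and decreasing. The functions $\psi'_m=(1+2\e_m)^{-1}\psi_m+2^{-m}$ decrease to $\varphi$. Each satisfies the hypotheses of Lemma \ref{FS} for a form $(1-\eta_m)\omega$ with $\eta_m>0$.

Fix $m$, and apply that lemma with a small $\delta$ and with $t=c\ell_V+K$. Here $c>0$ is small and rational, and $K$ is large. By \L ojasiewicz's inequality, the condition of the lemma holds near $V$, with $x'$ a nearest point of $V$. Away from $V$, the function $c\ell_V+K$ dominates every $v_\alpha$.

So the $(1-\eta_m)\omega$-psh functions $\max\{v_\alpha,c\ell_V+K\}$ differ by at most $2\delta$ on overlaps. Lemma \ref{glue} gives an $\omega$-psh function $\widetilde\psi_m$ with analytic singularities, within $2\delta$ of $\psi_m'$ on $V$. It remains to take $\delta\le2^{-m-4}$.
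\end{proof}

\section{Example}

Both examples use the function
\[
u(z,w)=\max\{\log|z|,\ -\log(-\log|w|)\},
\]
which is psh near the origin of $\mathbb{C}^2$.

\begin{ex}\label{Ex1}
(An extension may lose all singularities.)
The restriction of $u$ to the line $w=0$ is $\log|z|$. However, all Lelong numbers of $u$ vanish. So its multiplier ideals are trivial and its Bergman functions are smooth. Thus restricting the Demailly approximations of an extension does not give Theorem \ref{Main}(C), even for a smooth subvariety.
\end{ex}

\begin{ex}\label{Ex2}
(Normality cannot simply be dropped.)
Let $X$ be a nodal cubic curve, given by $zw=0$ near the node. Let $\varphi$ be equal to $u$ near the node and smooth elsewhere. It is $\theta$-psh for a sufficiently large K\"ahler form $\theta$. Its Lelong numbers on the two branches are $1$ and $0$.

Suppose that $\psi\ge\varphi$ has analytic singularities. If $\psi$ had a pole at the node, it would have a positive Lelong number on both branches, which is impossible. So $\psi$ is bounded near the node, and the Lelong number on the first branch cannot be approximated. What fails here is Lemma \ref{fiber}, because the normalization has a disconnected fiber.
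\end{ex}

\end{document}
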